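\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1.15in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\inprod}[2]{\left\langle #1, #2 \right\rangle}

\begin{document}

\title{The Dvoretzky dimension of a probability measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
E.\ Meckes showed that, under covariance and thin-shell hypotheses, most
$k$-dimensional marginals of a probability measure on $\R^d$ are nearly
Gaussian up to $k\approx\frac{2\log(d)}{\log(\log(d))}$, and that the
worst such measure allows no more. In this paper the critical dimension is
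determined for each individual measure, with the sharp constant. We give
conditions which are necessary and sufficient, up to an arbitrarily small
relative change in $k$, for typical $k$-dimensional marginals to be
asymptotically Gaussian. Nothing is assumed about the measure, $k$ may tend
to infinity at any rate, and the result holds in a scale of metrics running
from the bounded-Lipschitz distance to total variation. The main step is a
variational formula for the density of a random marginal.
\end{abstract}

\maketitle

\section{Introduction}

It has been known since the work of Sudakov \cite{Sud} and of Diaconis and
Freedman \cite{DF} that low-dimensional marginals of a high-dimensional
random vector tend to be Gaussian. For marginals of a fixed dimension $k$,
D\"umbgen and Zerial \cite{DZ} found necessary and sufficient conditions.
When $k$ grows with the ambient dimension $d$, the basic result is due to
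E.\ Meckes \cite{Mec}. If $X\in\R^d$ has bounded covariance and lies in a
thin shell, then most marginals of dimension
$k=\frac{c\log(d)}{\log(\log(d))}$ are close to Gaussian in the
bounded-Lipschitz distance when $c<2$, while for the vertices of the
cross-polytope this fails when $c>2$. Reeves \cite{Ree1} reached the same
range in the quadratic Wasserstein distance, for Gaussian projections and
under weaker assumptions; see \cite{AL} for a recent account. Special
measures do much better: for log-concave ones, Klartag \cite{Kla} showed
that $k$ can be a power of $d$. These results for growing $k$ give sufficient
conditions, which are at best sharp for the worst member of a class.

Meckes presented her result as a counterpart of Dvoretzky's theorem, and the
comparison suggests a more precise question. The logarithmic bound in
Dvoretzky's theorem is only the worst case of V.\ Milman's formula
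\cite{Mil}, which assigns a critical dimension to each norm; Milman and
Schechtman \cite{MS} proved that this formula has the right order for every
norm. The purpose of this paper is to find the critical dimension of every
probability measure, including its leading constant.

Some notation is needed to state the results. Let $X$ be a random vector in
$\R^d$ with law $\mu$. Let $\theta=(\theta_1,\dots,\theta_k)$ be a
Haar-distributed orthonormal frame independent of $X$, and put
$X_\theta:=(\inprod{X}{\theta_1},\dots,\inprod{X}{\theta_k})$. Write $Z_k$
for a standard Gaussian vector in $\R^k$ and $\gamma_k$ for its law, and let
$Z=Z_d$ be independent of $X$. For $0\le\epsilon\le1$, let
\[
d_\epsilon(U,V):=\sup_{\|f\|_\infty\le1,\ |f|_L\le1/\epsilon}
\big|\E f(U)-\E f(V)\big|,\qquad
\D_\epsilon(k):=\E\, d_\epsilon(X_\theta,Z_k),
\]
where $|f|_L$ is the Lipschitz constant and the last distance is computed
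conditionally on $\theta$. Thus $d_1$ is the bounded-Lipschitz distance,
$d_0$ is twice the total variation distance, and $\D_1(k)$ is the quantity
estimated in the main theorem of \cite{Mec}, with the variance normalized to
one. Note that $\D_\epsilon(k)$ increases with $k$ and decreases with
$\epsilon$.

The criterion is expressed through the effect of Gaussian noise on $X$. Let
\[
X^{(r)}:=\sqrt r\,X+\sqrt{1-r}\,Z,\qquad 0\le r\le1,
\]
and for $x\in\R^d$ and $s\ge0$ let
\begin{equation}\label{Idef}
I_x(s):=-\E\log\int
\exp\Big(\sqrt s\inprod{Z}{y-x}-\frac s2|y-x|^2\Big)\,d\mu(y).
\end{equation}
This is the relative entropy of $\sqrt s\,x+Z$ with respect to
$\sqrt s\,X+Z$. It is finite and nondecreasing in $s$, and $\E I_X(s)$ is
the mutual information between $X$ and $\sqrt s\,X+Z$. For a standard
Gaussian $X$ this mutual information is $\frac12\log\big((1+s)^d\big)$. We
compare $I_X$ with the truncated binomial expansion
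\[
b_k(s):=\frac12\log\sum_{j=0}^k\binom dj s^j,
\]
which satisfies
\begin{equation}\label{bk}
0\le b_k'\le\frac d2,\qquad b_k(s)\ge\frac k2\log\frac{sd}k,\qquad
b_k(s)\le\frac k2\log\frac{esd}k\quad\text{if }sd\ge k.
\end{equation}
Put
\[
\Gamma_\epsilon(k):=\frac1k\sup\Big\{b_k(s)-I_X(s):\
0\le s\le\frac{k^2}{\epsilon^2d}\Big\},
\]
with no upper limit on $s$ if $\epsilon=0$.

Throughout, $X,d,k$ and $\epsilon$ depend on a suppressed index
$n\to\infty$, with $k\le d$ and $k\to\infty$. Consider the following
conditions on $k$, none of which involves projections.
\begin{itemize}
\item[(i)] $d_1\big(\sqrt{k/d}\,|X|,\sqrt{k/d}\,|Z|\big)\to0$.
\item[(ii)] $d_0\big(X^{(k/d)},Z\big)\to0$.
\item[(iii)] $\Gamma_\epsilon(k)\to0$ in probability.
\end{itemize}
For $k=o(d)$, the first is the thin-shell condition
$\sqrt k\,(|X|^2/d-1)\to0$ in probability. The choice of metric enters only
through the range of $s$ in the third.

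\begin{thm}\label{main}
Let $X$ be an arbitrary random vector in $\R^d$. Fix $\delta\in(0,1)$ and
let $k'=\lfloor(1-\delta)k\rfloor$.
\begin{itemize}
\item[(a)] If {\rm(i)--(iii)} hold for $k$, then $\D_\epsilon(k')\to0$.
\item[(b)] If $\D_\epsilon(k)\to0$, then {\rm(i)--(iii)} hold for $k'$.
\end{itemize}
\end{thm}

Since $\delta$ is arbitrary, the dimension at which typical marginals stop
being Gaussian agrees, up to a factor $1+o(1)$, with the dimension at which
one of (i)--(iii) first fails. When (iii) fails with high probability, the
distance jumps to its largest possible value.

\begin{thm}\label{far}
With $k'$ as above, if $|X|^2/d\to1$ in probability, then for each fixed
$\eta>0$,
\[
\D_\epsilon(k)\ge2\,\P\big[\Gamma_\epsilon(k')>\eta\big]-o(1).
\]
\end{thm}

Both theorems rest on a formula for the density of a random marginal. If $X$
has a density, let $L_k$ be the conditional density of $X_\theta$ given
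$\theta$, taken with respect to $\gamma_k$ and evaluated at the random point
$X_\theta$.

\begin{thm}\label{formula}
Suppose that $X$ has a density, that $|X|^2/d\to1$ in probability, and that
$k\le(1-\delta)d$. Suppose also that for some constant $C$, with probability
tending to one, $I_X(s)\ge(1+\delta)\frac k2\log\frac{sd}k-Ck$ for all
$s\ge k/d$. Then
\[
\frac1k\Big(\log L_k-\sup_{s\ge0}\big[b_k(s)-I_X(s)\big]\Big)\to0
\qquad\text{in probability.}
\]
\end{thm}

\noindent{\bf Remark:} For vectors with i.i.d.\ coordinates and $k$
proportional to $d$, Theorem \ref{formula} is a noiseless form of the
replica-symmetric formula for random linear estimation, proved by Reeves and
Pfister \cite{RP} and by Barbier, Macris, Dia and Krzakala \cite{BMDK}.
Formulas of this kind for structured priors are proposed in \cite{Ree2}, and
a link with Gaussian marginals is pointed out in \cite{Ree1}. Here no
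structure is assumed, and the error is $o(k)$ however small $k$ is compared
with $d$. The theorems above are asymptotic: they do not give rates, and
they do not describe the window of relative width $o(1)$ around the critical
dimension.

\medskip

The criterion turns results on signals in Gaussian noise into exact
thresholds for marginals. Here is one instance.

\begin{cor}\label{tensor}
Fix an even $p\ge6$ and $c\in(0,1)$. Let $U$ be uniform on the unit sphere
of $\R^m$, let $d=m^p$, and let $X=\sqrt{cd}\,U^{\otimes p}+\sqrt{1-c}\,Z$.
Put
\[
\alpha_*:=\inf_{0<q<1}\frac{q+\log(1-q)}{\log(1-cq^p)}.
\]
If $k/m\to\alpha\in(0,\infty)$, then for every $\epsilon\in[0,1]$,
$\D_\epsilon(k)\to0$ if $\alpha<\alpha_*$ and $\D_\epsilon(k)\to2$ if
$\alpha>\alpha_*$.
\end{cor}

\subsection{Sharpness}

The threshold of \cite{Mec} is the worst case of Theorem \ref{main} under
the hypotheses of that paper. To see this, suppose that
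$\sup_{|\xi|=1}\E\inprod X\xi^2=O(1)$ and $\E\big||X|^2-d\big|=O(\sqrt d)$,
and let $\epsilon=1$ and $k=\frac{c\log(d)}{\log(\log(d))}$. We may
condition on $\big||X|^2-d\big|\le d^{3/4}$. Condition (i) is clear. If $X'$
is an independent copy of $X$, the $\chi^2$-divergence of $\sqrt s\,X+Z$
from $Z$ is $\E e^{s\inprod X{X'}}-1=O(s\sqrt d\,e^{2sd})$. As
$k/\sqrt d\to0$, this gives (ii).

For (iii), fix $\eta>0$ and split the integral in \eqref{Idef}. The part
where $\inprod xy>\eta d$ has mean $O(1/d)$ by Chebyshev's inequality. The
rest is at most $\exp(-\sqrt s\inprod Zx-s|x|^2/2+\eta sd)$ times a variable
of mean one. Hence
\[
I_x(s)\ge(1-o(1))\min\{sd/2,\log(d)\},
\]
uniformly for $x$ in the support and $sd\ge\sqrt k$. Since
$b_k(k^2/d)=(\frac c2+o(1))\log(d)$, \eqref{bk} shows that (iii) holds if
$c<2$. For the uniform measure on $\{\pm\sqrt d\,e_i\}$ one has
$I_X\le\log(2d)$, so Theorem \ref{far} gives $\D_1(k)\to2$ if $c>2$.

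None of the three conditions can be omitted. The last example violates only
(iii). For the same $k$, the vector $(1+k^{-1/4})Z$ violates only (i), and
$Z+\sqrt{d/k}\,e_1$ violates only (ii).

\section{Proofs}

Write $\kappa=k/d$. ``With high probability'' (w.h.p.) means with
probability tending to one, $o_P$ and $O_P$ have their usual meanings, and
$a\asymp b$ means that $a/b$ is bounded above and below by positive
constants. Integer parts are suppressed. We pass to subsequences freely, and
in particular assume that bounded ratios such as $\kappa$ converge. The
following form of Markov's inequality is used repeatedly: if $Y$ has density
$p$ and $q$ is another probability density, then
\begin{equation}\label{markov}
\P\big[q(Y)\ge e^up(Y)\big]\le e^{-u}.
\end{equation}

Two results on Gaussian measure are needed. The first is a form of Ehrhard's
inequality \cite{Ehr}. The second follows from Borell's reverse
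hypercontractivity \cite{Bor}; see \cite{MORSS}.

\begin{thm}[Ehrhard; Borell]\label{tools}
{\rm(a)} If $F:\R^d\to\R$ is convex, then $F(Z)$ has the law of $\psi(Z_1)$
for some convex $\psi:\R\to\R$.

{\rm(b)} If $Z,Z'$ are jointly Gaussian standard vectors whose
cross-covariance is $\rho'$ times the identity, and $0\le\rho'\le\rho<1$,
then $\P[Z\in A,Z'\in A']\ge(\gamma_d(A)\gamma_d(A'))^{1/(1-\rho)}$ for all
Borel sets $A,A'$.
\end{thm}

Let
\[
\imath(s):=-\log\int
\exp\Big(\sqrt s\inprod{Z}{y-X}-\frac s2|y-X|^2\Big)\,d\mu(y).
\]
A {\em profile} of $X$ is a random continuous nondecreasing function $I$
with $I(0)=0$, such that $(X,I)$ is independent of $Z$ and
\begin{equation}\label{profile}
\E\big[|\imath(s)-I(s)|^4\,\big|\,I\big]\le C(1+I(s))^2
\qquad\text{for all }s\ge0,
\end{equation}
with $C$ independent of $n$. Theorems \ref{main}--\ref{formula} will be
proved with an arbitrary profile $I$ in place of $I_X$. The use of Ehrhard's
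inequality in the next lemma follows Paouris and Valettas \cite{PV}; see
also \cite{Che}.

\begin{lem}\label{smooth}
$I_X$ is a profile of $X$. If $I$ is a profile of $X$ and $0<\tau<1$, then a
profile of $X^{(1-\tau^2)}$ is given by
\[
\tilde I(s):=I\Big(\frac{s(1-\tau^2)}{1+s\tau^2}\Big)
+\frac d2\log(1+s\tau^2).
\]
\end{lem}

\begin{proof}
Given $X=x$, the variable $-\imath(s)$ is a convex function of $Z$ and
$\E e^{-\imath(s)}=1$. Represent it as $\psi(Z_1)$ by Theorem
\ref{tools}(a). Bounding $\psi$ below by its tangent at $u$ in
$\E e^{\psi(Z_1)}=1$ gives $(\psi'(u)-u)^2\le u^2-2\psi(u)$. This says that
$y(u):=\sqrt{u^2-2\psi(u)}$ is $1$-Lipschitz, and so
$|\psi(u)+y(0)^2/2|\le y(0)|u|+u^2$. Taking means shows that
$y(0)^2\le C(1+I_x(s))$, and \eqref{profile} follows.

Now let $\tilde X=X^{(1-\tau^2)}$, and let $Y$ be $\sqrt s\,\tilde X$ plus
independent standard Gaussian noise. In terms of densities, the variable
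$\imath(s)$ belonging to $\tilde X$ is
\[
\log\frac{p(Y|X)}{p(Y)}+\log\frac{p(Y|\tilde X)}{p(Y|X)}.
\]
Given $(X,I)$, the first term is distributed as
$\imath\big(\frac{s(1-\tau^2)}{1+s\tau^2}\big)$. The second is distributed
as $J+\big(\frac{s\tau^2}{1+s\tau^2}\big)^{1/2}\inprod Z{Z'}$, where
$J=\frac d2\log(1+s\tau^2)$ and $Z'$ is an independent copy of $Z$. Its
centered fourth moment is at most $36J^2$.
\end{proof}

The next proposition contains Theorem \ref{formula}. Its proof trades linear
measurements of $X$ for observations of $X$ in white noise. The idea of such
an exchange comes from adaptive interpolation \cite{BM} and the
Hamilton--Jacobi method \cite{Mou}, and the use of white noise to
decorrelate a measure comes from Eldan \cite{Eld}. Here the exchange is made
separately for each realization, so that no quantity needs to concentrate
around a deterministic value.

\begin{prop}\label{var}
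Suppose that $X$ has a density, $|X|^2/d\to1$ in probability and
$k\le(1-\delta)d$. Let $I$ be a profile of $X$.
\begin{itemize}
\item[(a)] For each fixed $T$,
$\log L_k\ge\sup_{s\le T\kappa}[b_k(s)-I(s)]-o_P(k)$.
\item[(b)] There is a $T=T(\delta)$ such that w.h.p.\ the following holds:
if $I(s)\le(1-\delta)\frac k2\log\frac s\kappa$ for some $s\ge T\kappa$,
then $\log L_k\ge k$.
\item[(c)] If w.h.p.\ $I(s)\ge(1+\delta)\frac k2\log\frac s\kappa-Ck$ for
all $s\ge\kappa$, then $\log L_k\le\sup_{s\ge0}[b_k(s)-I(s)]+o_P(k)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $U=X/\sqrt d$ have density $p$. Let $G_j$ consist of the first $j$ rows
of a $k\times d$ standard Gaussian matrix, and let $B$ be a Brownian motion
in $\R^d$, these being independent of each other and of $(X,I)$. Let
$\F_{j,t}$ be generated by $G_j$, $G_jU$ and $(uU+B_u)_{u\le t}$. Define
\[
\Phi(j,t):=-\log\int\delta_0(G_jv)\,
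e^{\inprod{B_t}v-t|v|^2/2}\,p(U+v)\,dv,
\]
where $\delta_0(G_jv)\,dv$ is Lebesgue measure on $\ker G_j$ divided by
$\det(G_jG_j^T)^{1/2}$. After normalization and translation by $U$, the
measure being integrated is the conditional law of $U$ given $\F_{j,t}$. For
$t>0$ this law has a mean $a_{j,t}$; put $M_{j,t}=|U-a_{j,t}|^2$.

The variable $\Phi(0,sd)$ is a version of $\imath(s)$, while
$e^{-\Phi(k,0)}$ is the conditional density of $G_kU$ at its observed value.
Now $G_kU=(G_kG_k^T/d)^{1/2}X_\theta$ for a Haar frame $\theta$. Moreover
$|X_\theta|^2=k+o_P(k)$, and $\det(G_kG_k^T)$ is a product of independent
$\chi^2$ variables with $d,\dots,d-k+1$ degrees of freedom. Therefore
\begin{equation}\label{LPhi}
\log L_k=\frac12\log\binom dk+\frac k2\log(2\pi\kappa)-\Phi(k,0)+o_P(k).
\end{equation}
The sum of the first two terms lies between $\frac k2\log(2\pi)$ and
$\frac k2\log(2\pi e)<2k$.

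We first record three estimates on increments of $\Phi$. Let $G$ consist of
rows $j+1,\dots,j+w$, let $z$ be an $\F_{j,t}$-measurable vector, and let
$m,u>0$, $t'>t$ and $0<\lambda\le1$. Each of the following holds with
probability at least $1-e^{-u}$:
\begin{align}
\Phi(j+w,t)-\Phi(j,t)&\le\frac w2\log(2\pi m)+\frac{|G(U-z)|^2}{2m}+u,
\label{jup}\\
\Phi(j,t')-\Phi(j,t)&\le\frac{t'-t}2|U-z|^2+\inprod{U-z}{B_{t'}-B_t}+u,
\label{tup}\\
\Phi(j,t')-\Phi(j,t)&\ge(1-\lambda)\frac{t'-t}2|U-\bar a|^2-\frac u\lambda
\qquad\text{for all }t'>t.\label{tlow}
\end{align}
Here $\bar a$ is the average of $a_{j,\cdot}$ over $[t,t']$, and in
\eqref{tlow} we require $t>0$ unless $\lambda=1$. Indeed,
$e^{\Phi(j,t)-\Phi(j+w,t)}$ is the density of $GU$ given $\F_{j,t}$ and $G$,
at its observed value. Comparing it with $N(Gz,m\,\mathrm{Id})$ in
\eqref{markov} gives \eqref{jup}. Comparing the conditional law of
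$(t'-t)U+B_{t'}-B_t$ with that of $(t'-t)z+B_{t'}-B_t$ gives \eqref{tup}.
Finally, given $U$ and $G_j$, the process $e^{-\Phi(j,t)}$ is a positive
martingale in $t$, and
$d\Phi=\inprod{U-a_{j,t}}{dB_t}+\frac12M_{j,t}\,dt$ by It\^o's formula. The
maximal inequality for the exponential supermartingale of
$-\lambda\int\inprod{U-a}{dB}$ and the convexity of $|\cdot|^2$ give
\eqref{tlow}.

Fix a large integer $N$, and put $w=k/N$. By a {\em grid} we mean a
deterministic set $\T$ of boundedly many times $t\asymp k$, in which
consecutive elements have difference $\asymp k$ and ratio at most $1+1/N$.
Estimates which hold w.h.p.\ at each point of a grid hold w.h.p.\ at all of
them, and so may be used at a random one. Given numbers $n_l\ge0$ with
$n_{l+1}=n_l-w$, let
\[
V_l:=\min_{t\in\T}\Big[\Phi(lw,t)+\frac{n_l}2\log\frac{2\pi n_l}t\Big],
\qquad 0\le l\le N.
\]
Constants denoted by $C$ below do not depend on $N$.

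\smallskip

(a) Let $t_*\asymp k$ be deterministic. Take a grid with endpoints $w/2$ and
$t_*$, and let $n_l=k-lw$. For $l<N$, let $t$ attain the minimum in $V_l$.
If $t$ has a predecessor $t^-$ in $\T$, then
$\Phi(lw,t)-\Phi(lw,t^-)\le n_l(t-t^-)/(2t^-)$. So \eqref{tlow}, with
$\lambda=k^{-1/2}$ and $u=k^{1/4}$, shows that w.h.p.\ the
$\F_{lw,t}$-measurable vector $z=\bar a$ satisfies
$|U-z|^2\le(1+2/N)n_l/t$. If $t=w/2$, then $z=0$ has this property. By
\eqref{jup} with $m=n_l/t$, w.h.p.
\[
\Phi((l+1)w,t)\le\Phi(lw,t)+\frac w2\log\frac{2\pi en_l}t+\frac{2w}N.
\]
Since $n_{l+1}\log(n_l/n_{l+1})\ge w-w^2/n_l$, it follows that
$V_{l+1}\le V_l+\frac{w^2}{2n_l}+\frac{2w}N$. Summing gives
$V_N\le V_0+Ck\log(N)/N$. Also $V_N\ge\Phi(k,0)-O_P(1)$, by \eqref{tlow}
with $\lambda=1$. As $N$ is arbitrary,
\[
\Phi(k,0)\le\Phi(0,t_*)+\frac k2\log\frac{2\pi k}{t_*}+o_P(k).
\]

By \eqref{markov}, $\log L_k\ge\log L_j-O_P(1)$ for $0\le j\le k$, where
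$L_0=1$. Applying the last display with $j$ in place of $k$, together with
\eqref{LPhi} and \eqref{profile}, we obtain
\[
\log L_k\ge\frac12\log\Big[\binom djs^j\Big]-I(s)-o_P(k)
\]
for deterministic $s\asymp\kappa$ and $j\asymp k$ with $j\le k$. This is also
true for $j=o(k)$, when the first term on the right is at most $o(k)$.
Choosing the best $j$ gives $\log L_k\ge b_k(s)-I(s)-o_P(k)$. Since $I$ is
nondecreasing and $b_k'\le d/2$, the supremum over $s\le T\kappa$ is
approximated within any fixed multiple of $k$ by using $s=0$ and boundedly
many such $s$. This proves (a).

\smallskip

(b) Let $t_i=e^ik$, and let $z_i$ be the average of $a_{0,\cdot}$ over
$[k,t_i]$. W.h.p.\ all of the following hold for all integers $i\ge1$. By
\eqref{tlow},
\[
\Phi(0,t_i)\ge\frac{t_i}8|U-z_i|^2-3\sqrt k,\qquad
\Phi(k,0)\le\Phi(k,t_i)+\sqrt k.
\]
By the $\chi^2$ tail bound, $|G_k(U-z_i)|^2\le2ki|U-z_i|^2$. And \eqref{jup}
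holds from $(0,t_i)$ to $(k,t_i)$ with $z=z_i$, $m=i^2e^{-i}$ and
$u=\sqrt k+i$. If in addition $\Phi(0,t_i)\le(1-\frac\delta2)\frac{ki}2$,
then $|U-z_i|^2\le9ie^{-i}$, and
\[
\Phi(k,0)\le-\frac{\delta ki}4+k\log(i)+i+Ck.
\]
When $i$ and $k$ are large in terms of $\delta$ this is at most $-k$, and
then $\log L_k\ge k$ by \eqref{LPhi}. Under the assumption in (b), there is
an $i\ge\log(T)-1$, determined by $I$, with
$I(e^i\kappa)\le(1-\delta)\frac{k(i+1)}2$. For large $T$, \eqref{profile}
shows that w.h.p.\ this $i$ has the required property.

\smallskip

(c) By \eqref{profile}, w.h.p.
\begin{equation}\label{growth}
\Phi(0,e^ik)\ge\Big(1+\frac\delta2\Big)\frac{ki}2-Ck
\qquad\text{for all integers }i\ge0;
\end{equation}
indeed, given an $I$ satisfying the hypothesis, the $i$th inequality fails
with probability $O(k^{-2}(1+i)^{-2})$. Conditioning the law of $U$ on
$|U|\le2$ lowers $\Phi(0,\cdot)$ by at most $o(1)$, and by \eqref{markov}
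it lowers $\log L_k$ by at most $O_P(1)$. In view of \eqref{LPhi} and
\eqref{profile}, it is therefore enough to assume $|U|\le2$ and
\eqref{growth}, and to find for each large $N$ a grid for which, w.h.p.,
\begin{equation}\label{goal}
\Phi(k,0)\ge\min\Big\{2k,\ \min_{t\in\T}
\Big[\Phi(0,t)+\frac k2\log\frac{2\pi k}t\Big]\Big\}-\frac{Ck\log(N)}N.
\end{equation}
This time let $n_l=k+w-lw$. We use the identity behind the energy method for
projections (see \cite{Mat}). If $G$ is a standard Gaussian matrix with $h$
rows, $\nu$ is absolutely continuous on a subspace of dimension greater than
$h$, and $F\ge0$, then the coarea formula gives
\begin{equation}\label{energy}
\E\int\delta_0(Gv)F(G,v)\,d\nu(v)
=\int(2\pi|v|^2)^{-h/2}\,\E\big[F(G,v)\,\big|\,Gv=0\big]\,d\nu(v).
\end{equation}

The first step is to choose the top of the grid, $t_*=e^{i_0}k$. Let $\nu$
be the measure integrated in the definition of $\Phi(0,t_*)$. For $i\ge i_0$
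let $D_i=\{|v|^2\le e^{-i}\}$, and let $v_i$ be the barycenter of $\nu$ on
$D_i$. By Jensen's inequality,
\[
e^{-\Phi(0,e^ik)}\ge\nu(D_i)
\exp\big(\inprod{B_{e^ik}-B_{t_*}}{v_i}-k/2\big).
\]
The inner product is conditionally a centered Gaussian of variance at most
$k$, so w.h.p.\ it exceeds $-k-i$ for all $i$. With \eqref{growth}, this
shows that w.h.p., for $j\le k$,
\begin{align*}
\int|v|^{-j}d\nu&\le e^{ji_0/2}\nu(\R^d)
+\sum_{i\ge i_0}e^{j(i+1)/2}\nu(D_i)\\
&\le\exp\Big(Ck-\frac{i_0}2\Big[\Big(1+\frac\delta2\Big)k-j\Big]\Big),
\end{align*}
with $C$ independent of $i_0$. By \eqref{energy} and Markov's inequality,
each $e^{-\Phi(lw,t_*)}$ w.h.p.\ obeys the same bound with $j=lw$. For
$N\ge4/\delta$, the expression minimized in $V_l$ is thus at least
$\delta ki_0/8-Ck$ at $t=t_*$. Fix $i_0$ so that this is at least $2k$.

The next step is to choose the other grid points. Let $\Sigma_{j,t}$ be the
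conditional covariance of $U$ given $\F_{j,t}$. The filtering equation
$da_{j,t}=\Sigma_{j,t}\,d\tilde B_t$, where $\tilde B$ is the innovation
Brownian motion, gives $\int_0^\infty\E\|\Sigma_{j,t}\|_{HS}^2\,dt\le4$.
Each grid point below $t_*$ can be chosen freely in an interval of length
$\asymp k$. So there is a grid, with least element in $[w,2w]$, such that
$\E\|\Sigma_{j,t}\|_{HS}^2\to0$ for all $t\in\T\setminus\{t_*\}$ and all
multiples $j\le k$ of $h:=w/N$.

Fix such $t$ and $j<k$. Let $V=U-a_{j,t}$, and let $U'$ be a conditionally
independent copy of $U$ given $\F_{j+h,t}$. By the choice of the grid, the
three vectors $U-a_{j+h,t}$, $U'-a_{j+h,t}$ and $a_{j+h,t}-a_{j,t}$ have
pairwise inner products $o_P(1)$. Hence
\begin{equation}\label{orth}
M_{j,t}\ge M_{j+h,t}-o_P(1),\qquad \inprod{U-U'}V=M_{j+h,t}+o_P(1).
\end{equation}
Let $G$ consist of rows $j+1,\dots,j+h$. Apply \eqref{energy}, conditionally
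on $U$ and $\F_{j,t}$, to the law of $U$ given $\F_{j,t}$ translated by
$-U$, and to
\[
F(G,v)=\Big(\frac{2\pi\inprod vV^2}{|V|^2}\Big)^{h/2}
\exp\Big(\frac{|GV|^2}{2|V|^2}\Big).
\]
Given $Gv=0$, the entries of $GV/|V|$ are independent with variance
$1-\frac{\inprod vV^2}{|v|^2|V|^2}$. The integrand on the right of
\eqref{energy} therefore equals one, which means that
\[
\E\big[e^{\Phi(j,t)-\Phi(j+h,t)}F(G,U'-U)\big]=1.
\]
Now use Markov's inequality, \eqref{orth}, and $|GV|^2/|V|^2=h+o_P(k)$. On
any event where $M_{j+h,t}$ is bounded away from zero,
\begin{equation}\label{jlow}
\Phi(j+h,t)-\Phi(j,t)\ge\frac h2\log(2\pi eM_{j+h,t})
-\frac h2\log\frac{M_{j,t}}{M_{j+h,t}}-o_P(k).
\end{equation}

Finally, let $t$ attain the minimum in $V_{l+1}$. If $t=t_*$, then
$V_{l+1}\ge2k$. Otherwise $t$ has a successor $t^+$, and
$\Phi((l+1)w,\cdot)$ increases by at least $n_{l+1}(t^+-t)/(2t^+)$ between
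$t$ and $t^+$. By \eqref{tup} with $z=a_{(l+1)w,t}$, w.h.p.
\[
M_{(l+1)w,t}\ge\Big(1-\frac2N\Big)\frac{n_{l+1}}t\ge\frac1{CN}.
\]
By \eqref{orth} the same bound holds, up to $o_P(1)$, for $M_{j,t}$ at all
smaller multiples $j$ of $h$. Sum \eqref{jlow} over the $N$ steps from $lw$
to $(l+1)w$. The second terms telescope and $M_{lw,t}\le16$, so w.h.p.
\[
\Phi((l+1)w,t)\ge\Phi(lw,t)+\frac w2\log\frac{2\pi en_{l+1}}t
-\frac{Cw\log(N)}N.
\]
Since $n_l\log(n_l/n_{l+1})\le w+w^2/n_{l+1}$, in either case
\[
V_{l+1}\ge\min\{2k,V_l\}-\frac{w^2}{2n_{l+1}}-\frac{Cw\log(N)}N.
\]
Thus $V_N\ge\min\{2k,V_0\}-Ck\log(N)/N$. Evaluating at the least grid point
and using \eqref{tup} with $z=0$ gives $V_N\le\Phi(k,0)+Cw$ w.h.p. Since
$V_0$ is at least the inner minimum in \eqref{goal} minus $Cw$, this proves
\eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
By \eqref{bk} and the hypothesis, there is a constant $T$ such that w.h.p.\
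$b_k(s)\le I(s)$ for all $s\ge T\kappa$. Apply parts (a) and (c) of
Proposition \ref{var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{far}]
We may assume that $\epsilon>0$, since $\Gamma_\epsilon\uparrow\Gamma_0$ as
$\epsilon\downarrow0$ for each $n$. Decreasing $k$ and $\delta$ while
keeping $k'$, we may also assume that $k\le(1-\delta)d$ and
$k'\le(1-\delta)k$. Let $\tau^2=\epsilon^2\sqrt{\log(k)}/k$ and
$\tilde X=X^{(1-\tau^2)}$, with the profile $\tilde I$ of Lemma
\ref{smooth}. Since $u/\log(e+u)$ is increasing, we have, uniformly for
$u=s/\kappa\le k/\epsilon^2$,
\[
\tilde I(s)\le I(s)+\frac k2u\tau^2\le I(s)+o(k)\log(e+u).
\]
On the event $\Omega=\{\Gamma_\epsilon(k')>\eta\}$, some $s$ in this range
has $I(s)<b_{k'}(s)-\eta k'$. Let $T$ be a large constant. If
$s\ge T\kappa$, then $\tilde I(s)\le(1-\frac\delta2)\frac k2\log(u)$ by
\eqref{bk}, and Proposition \ref{var}(b) applies to $\tilde X$. If
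$s<T\kappa$, part (a) applies. So for some constant $c>0$, the variable
$L_k$ belonging to $\tilde X$ is at least $e^{ck}$ with probability at least
$\P[\Omega]-o(1)$. That is, there are sets $A_\theta\subseteq\R^k$ with
\[
\gamma_k(A_\theta)\le e^{-ck},\qquad
\P[\tilde X_\theta\in A_\theta]\ge\P[\Omega]-o(1).
\]

Let $F_\theta(y)=\P[\sqrt{1-\tau^2}\,y+\tau Z_k\in A_\theta]$ and
$H_\theta=\{F_\theta\ge1/k\}$. Then
$\P[X_\theta\in H_\theta]\ge\P[\Omega]-o(1)$ and
$\int F_\theta\,d\gamma_k\le e^{-ck}$. The Cauchy--Schwarz inequality gives
$F_\theta(y)^2\le F_\theta(y')e^{|y-y'|^2/\tau^2}$, so
$F_\theta\ge e^{-o(k)}$ on the $2\epsilon$-neighborhood of $H_\theta$. This
neighborhood therefore has Gaussian measure $o(1)$, uniformly in $\theta$.
The test function $\max\{-1,1-\operatorname{dist}(\cdot,H_\theta)/\epsilon\}$
completes the proof.
\end{proof}

Proposition \ref{var} determines $L_k$ only up to a factor $e^{o(k)}$,
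whereas Theorem \ref{main}(a) requires $L_k\to1$. The next proposition
closes this gap. It is a conditional second moment argument (compare
\cite{PWB}), in which the second moment is not computed, but is compared
with the densities of the vectors $X^{(r)}$.

\begin{prop}\label{upgrade}
Suppose that $X$ has a density, $k\asymp K$, $k\le(1-\delta)K$ and
$K\le(1-\delta)d$. If {\rm(i)} and {\rm(ii)} hold for $K$ and
$\log L_K\le o_P(k)$, then $\D_0(k)\to0$.
\end{prop}

\begin{proof}
If $\kappa\to0$, then by (i) some shell
$\{x:\sqrt k\,\big||x|^2/d-1\big|\le o(1)\}$ has probability tending to one.
In this case we condition $X$ on the shell, which affects neither the
hypotheses nor the conclusion. Let $f=d\mu/d\gamma_d$. The density of
$X^{(r)}$ with respect to $\gamma_d$ is
\[
f_r(\xi)=\int f\,dN\big(\sqrt r\,\xi,(1-r)\mathrm{Id}\big),
\]
and by (ii), $f_r\to1$ in $L^1(\gamma_d)$ uniformly for $r\le K/d$. Write
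$\nu_y=N(y,(1-\kappa)\mathrm{Id})$.

\smallskip

{\em Step 1: coordinates.} Let $e_1,e_2$ be obtained from $X,Z$ by the
Gram--Schmidt process, let $\Pi$ be their span, and put
\[
v(\alpha)=\cos(\alpha)e_1+\sin(\alpha)e_2,\qquad
\omega(\alpha)=\sin(\alpha)e_1-\cos(\alpha)e_2.
\]
Let $\alpha\in(0,\frac\pi2)$ be independent of $(X,Z)$, with density
$\beta(\alpha)$ proportional to $\cos^{k-1}(\alpha)\sin^{d-k-1}(\alpha)$.
Let $E$ be the span of $v(\alpha)$ and a uniform $(k-1)$-dimensional
subspace of $\Pi^\perp$. Then $E$ is Haar distributed and independent of
$X$, and $Y:=P_EX=|X|\cos(\alpha)v(\alpha)$. Let $L=L_k$ be defined using
$E$. Draw $X'$ from the conditional law of $X$ given $(E,Y)$, using fresh
randomness, and write
\[
X'=Y+g\,\omega(\alpha)+W,\qquad W\in\Pi^\perp.
\]
With $\cos^2(\alpha_0)=\kappa$, introduce the rescaled coordinates
\[
A=\sqrt d\,(\alpha-\alpha_0),\qquad H=\sqrt\kappa\,g,\qquad
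R=\sqrt k\Big(\frac{|W|^2}{d-k}-1\Big).
\]

The conditional law of $X'$ has density $f/L$ with respect to the standard
Gaussian measure on $Y+E^\perp$. If $X'$ were drawn from that Gaussian
measure instead, then given $(X,Z)$ the variables $\alpha,g,W$ would be
independent, with $g$ standard normal, $W$ rotation invariant in
$\Pi^\perp$, and $|W|^2\sim\chi^2_{d-k-1}$. Let $Q$ be the resulting law of
$X'$ given $(X,Z)$, restricted to $g<|X|\sin(\alpha)$. On this set
$P_\Pi X'=X-(|X|\sin(\alpha)-g)\omega(\alpha)$, so $\alpha$ and
$|X|\sin(\alpha)-g$ are polar coordinates about $X$. For any function
$\chi\ge0$ of $(X,Z,\alpha,g,W)$ which vanishes off this set,
\begin{equation}\label{second}
\E\big[L\chi\,\big|\,X,Z\big]=\int\chi f\,dQ.
\end{equation}
Using the polar coordinates in $\Pi$, we find for every $y\in\Pi$ that
\begin{equation}\label{ratio}
\frac{dQ}{d\nu_y}=
\frac{\sqrt{2\pi}(1-\kappa)\beta(\alpha)}{|X|\sin(\alpha)-g}\,J(R)\,
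\exp\Big(\frac{\kappa g^2-2g\inprod{\omega(\alpha)}y+|Y-y|^2}
{2(1-\kappa)}\Big),
\end{equation}
where $J$ is the ratio of the densities of $\chi^2_{d-k-1}$ and
$(1-\kappa)\chi^2_{d-2}$ at $|W|^2$. Explicitly,
\[
J(R)=J(0)\big(1+R/\sqrt k\big)^{-(k-1)/2}e^{\sqrt kR/2}.
\]
By Stirling's formula, $J(0)=\sqrt{1-\kappa}+o(1)$, $\beta\le C\sqrt d$, and
$\beta(\alpha)/\sqrt d\to\pi^{-1/2}e^{-A^2}$ locally uniformly in $A$. In
particular $A$ is tight. By (i), so is
\[
\zeta:=\big(\sqrt\kappa\,(|X|-\sqrt d),\ \inprod Z{e_1},\
\inprod Z{e_2}-\sqrt d\big).
\]

\smallskip

{\em Step 2: $H=o_P(\sqrt k)$.} Let $F$ be a uniform $(K-k)$-dimensional
subspace of $E^\perp$, and let $S=\inprod{P_FX'}{P_FX}/|P_FX'|$. If
$P_{E\oplus F}X$ were replaced by a standard Gaussian vector in $E\oplus F$,
with $X'$ generated from its $E$-component by the same kernel as before,
then $S$ would be standard normal. The true joint law has density $L_K$ with
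respect to this one. Hence for fixed $\eta>0$,
\[
\P\big[|S|>\eta\sqrt k\big]\le\P\big[L_K>e^{\eta^2k/4}\big]
+2e^{-\eta^2k/4}\to0.
\]
Since $\dim F\to\infty$, the rescaled projection onto $F$ asymptotically
preserves the lengths of $X-Y$ and $X'-Y$ and the angle between them. So
$S/\sqrt{K-k}=g/|X'-Y|+o_P(1)$. Thus $g=o_P(\sqrt d)$, as claimed.

\smallskip

{\em Step 3: $H$ and $R$ are tight.} Let $\mathcal G$ be the event that
$|\zeta|$, $|A|$ and $\sqrt k\,\big||X'|^2/d-1\big|$ are at most a constant
$C_0$, and that $|H|\le\eta_n\sqrt k$, where $\eta_n\to0$ slowly. Since $X'$
has law $\mu$, the probability of $\mathcal G$ can be made as close to one
as we like. On $\mathcal G$ we have $|Y|=\sqrt k+O(1)$, and the identity
$|W|^2=|X'|^2-|Y|^2-g^2$ gives $R=O(1+H^2/\sqrt k)$. Consequently
$\log J(R)\le O(1)+o(1)H^2$, and it is enough to show that $H$ is tight.

For integers $u$ with $|u|\le\eta_n\sqrt k+1$, let
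\[
\alpha_u=\alpha_0-\frac u{\sqrt d},\qquad
r_u=\cos^2(\alpha_u)=(1+o(1))\kappa,\qquad y_u=\sqrt\kappa\,X^{(r_u)}.
\]
For bounded $\zeta$ one has $y_u=\sqrt k\,v(\alpha_u)+O(\sqrt\kappa)$. So on
$\mathcal G\cap\{|H-u|\le1\}$,
\[
g\inprod{\omega(\alpha)}{y_u}=(1+o(1))u^2+O(1+|u|),\qquad
|Y-y_u|\le\sqrt\kappa\,|u|+O(1).
\]
The exponent in \eqref{ratio} with $y=y_u$ is then at most
$-(\frac12-o(1))u^2+O(1+|u|)$, and $dQ/d\nu_{y_u}\le Ce^{-u^2/4}$. By
\eqref{second}, for every integer $M$,
\begin{equation}\label{tail}
\E\big[L\,\mathbf 1_{\mathcal G\cap\{|H|>M\}}\,\big|\,X,Z\big]
\le C\sum_{M\le|u|\le\eta_n\sqrt k+1}e^{-u^2/4}f_\kappa(X^{(r_u)}).
\end{equation}

To bound this sum, let $r'=K/d$ and $A_0=\{f_{r'}\le2\}$. By (ii), the set
$\mathcal S$ of those $x$ with $\P[X^{(r')}\in A_0|X=x]\ge\frac12$ has
$\mu(\mathcal S)\to1$. There is a constant $\rho<1$ with $r_u\le\rho^2r'$
for all $u$. Realize the law of $X^{(r_u)}$ by adding further noise to
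$X^{(r')}$. Given $X$, the two vectors are then Gaussian with correlation at
most $\rho$. Theorem \ref{tools}(b) and Jensen's inequality give, for any
Borel set $A'$,
\[
\Big(\tfrac12\P\big[X\in\mathcal S,X^{(r_u)}\in A'\big]\Big)^{\frac1{1-\rho}}
\le\P\big[X^{(r')}\in A_0,X^{(r_u)}\in A'\big]\le2\gamma_d(A').
\]
Take $A'=\{f_\kappa>e^{u^2/8}\}$, for which $\gamma_d(A')\le e^{-u^2/8}$,
and sum over $u$. Outside an event determined by $(X,Z)$ of probability
$o(1)+Ce^{-cM^2}$, the right side of \eqref{tail} is at most $Ce^{-cM^2}$.
Since $\E[1/L]\le1$, the Cauchy--Schwarz inequality now gives
$\P[\mathcal G\cap\{|H|>M\}]\le o(1)+Ce^{-cM^2/2}$.

\smallskip

{\em Step 4: the main term.} Let $y_0=\sqrt\kappa\,X^{(\kappa)}$ and
$\nu=\nu_{y_0}$, and define $\mathbf S=(S_1,S_2,S_3)$ on $\R^d$ by
\[
S_1=\frac{\inprod{x-y_0}{y_0}}{\sqrt k},\quad
S_2=\sqrt\kappa\inprod{x-y_0}{e_1},\quad
S_3=\sqrt k\Big(\frac{|x-y_0|^2}{d-k}-1\Big).
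\]
Under $\nu$, the Laplace transform of $\mathbf S$ converges to that of a
fixed, possibly degenerate, Gaussian vector. We claim that, in probability,
\begin{equation}\label{weak}
\int\Psi(\mathbf S)(f-1)\,d\nu\to0
\qquad\text{for every bounded continuous }\Psi.
\end{equation}
Tilting $\nu$ by $e^{\inprod\lambda{\mathbf S}}$ gives another Gaussian
measure with scalar covariance. Completing the square shows that for bounded
$\lambda\in\R^3$,
\begin{equation}\label{laplace}
\frac{\int e^{\inprod\lambda{\mathbf S}}f\,d\nu}
{\int e^{\inprod\lambda{\mathbf S}}\,d\nu}
=f_r\big(c\,(X^{(\kappa)}+c'e_1)\big),
\end{equation}
where $r,c,c'$ are deterministic, $c'=O(1)$, and
\[
\frac r{1-r}=\frac\kappa{1-\kappa}\Big(1-\frac{2\lambda_3}{\sqrt k}\Big),
\qquad
c=1+\frac{(1-\kappa)(\lambda_1+\lambda_3)}{\sqrt k}+O\Big(\frac1k\Big).
\]
Given $X$, adding $c'e_1$ is a bounded shift of a Gaussian vector with
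covariance $(1-\kappa)\mathrm{Id}$. So the law of $X^{(\kappa)}+c'e_1$ is
contiguous to that of $X^{(\kappa)}$, and hence to $\gamma_d$. If
$\lim\kappa>0$, then $c=1+O(d^{-1/2})$, and dilation by $c$ preserves
contiguity to $\gamma_d$. In that case \eqref{laplace} tends to one in
probability for every $\lambda$, and \eqref{weak} follows from the
continuity theorem for Laplace transforms.

If $\kappa\to0$, then for given $\lambda_1,\lambda_2$ choose
$\lambda_3=-\lambda_1+o(1)$ so that $c=1$. Again \eqref{laplace} tends to
one. Now the limit of $S_3$ under $\nu$ is zero, and on the shell supporting
$f$,
\[
S_3=\frac{\sqrt k}{d-k}\Big[(|x|^2-d)-2\sqrt k\,S_1-(|y_0|^2-k)\Big]
=o_P(1)\,(1+|S_1|).
\]
Since $\lambda_1$ is arbitrary, all exponential moments of $(S_1,S_2)$ under
$f\,d\nu$ stay bounded, and the term $\lambda_3S_3$ can be dropped. So
\eqref{weak} holds in this case too.

Write $y_0=|y_0|v(\alpha_0+A_*/\sqrt d)$. Both $A_*$ and $|y_0|-\sqrt k$ are
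linear functions of $\zeta$, up to $o(1)$. Expanding the sines and cosines
gives, uniformly for bounded $\zeta,A,H,R$,
\begin{align*}
S_1&=\sqrt\kappa\,|X|-|y_0|-\sqrt{1-\kappa}\,A+o(1),\\
S_2&=\kappa S_1+\sqrt{1-\kappa}\,\big(H-\kappa(A-A_*)\big)+o(1),\\
S_3&=R+o(1).
\end{align*}
In the limit this is an invertible affine change of variables. Conversely,
if $\zeta$ and $\mathbf S$ are bounded, then $X-P_\Pi x$ has a component
$O(1)$ along $y_0$ and a positive component $\asymp\sqrt d$ along
$\omega(\alpha_0+A_*/\sqrt d)$. So $x$ lies in the region covered by the
coordinates of Step 1, with $A$, and then $H$ and $R$, bounded. For $y=y_0$,
the numerator of the exponent in \eqref{ratio} is
\[
H^2-2H(A-A_*)+S_1^2+\kappa(A-A_*)^2+o(1),
\]
and $J(R)=\sqrt{1-\kappa}\,e^{R^2/4}+o(1)$.

Let $\chi=\chi(A,H,R)$ be continuous and compactly supported, with values in
$[0,1]$. The above shows that $\chi\,dQ/d\nu=\Psi_\zeta(\mathbf S)+o(1)$,
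uniformly on $\R^d$ and for bounded $\zeta$. Here $\Psi_\zeta$ is continuous
and compactly supported, and depends continuously on $\zeta$ in the uniform
norm. Apply \eqref{weak} to $\Psi=1$ and to a finite net of the functions
$\Psi_\zeta$. By \eqref{second},
\[
\E\big[L\chi\,\big|\,X,Z\big]=\int\chi\,dQ+o_P(1)\le1+o_P(1).
\]

Fix $\eta>0$. By Step 3, $\chi$ can be chosen with $\E\chi\ge1-\eta$ for
large $n$. Let $\Omega$ be the event that $\E[L\chi|X,Z]\le1+\eta$. Since
$\E[1/L]\le1$,
\[
\E\big[(L+L^{-1}-2)\chi\mathbf 1_\Omega\big]\le3\eta+o(1).
\]
Hence $L\to1$ in probability, and $\D_0(k)=2\,\E(1-1/L)_+\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $K$ for the dimension called $k$ in the statement, and let
$k=(1-\frac\delta2)K$, so that $k'<k<K$.

\smallskip

(a) Since $\D_\epsilon\uparrow\D_0$ as $\epsilon\downarrow0$ for each $n$,
we may assume that $\epsilon>0$. Let
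\[
\eta=\delta/4,\qquad\tau^2=(\epsilon^2/K)^{1+\eta},\qquad
\tilde X=X^{(1-\tau^2)}.
\]
Then $|\tilde X_\theta-X_\theta|=O_P(\tau\sqrt K)=o_P(\epsilon)$, so it is
enough to prove that $\D_0(k')\to0$ for $\tilde X$. This vector has a
density and still satisfies (i) and (ii) for $K$.

Let $\tilde I$ be as in Lemma \ref{smooth}, and let $u=sd/K$. We have
$s\le u$ and $(1+s\tau^2)^d\ge(1+u\tau^2)^K$. So (iii), \eqref{bk} and the
monotonicity of $I$ give, uniformly for $u\ge1$,
\begin{align*}
\tilde I(s)&\ge\frac K2\log\min\Big\{u(1-\tau^2),\
\frac K{\epsilon^2}(1+u\tau^2)\Big\}-o_P(K)\\
&\ge\frac K{2(1+\eta)}\log(u)-o_P(K),
\end{align*}
where we used $1+u\tau^2\ge(u\tau^2)^{1/(1+\eta)}$. Since
$(1+\eta)(1-\frac\delta2)<1$, the hypothesis of Proposition \ref{var}(c)
holds for $\tilde X$ and $k$, with a smaller $\delta$. For the same reason,
there is a constant $T$ such that w.h.p.\ $\tilde I(s)\ge b_k(s)$ whenever
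$u\ge T$. For $u\le T$, the argument of $I$ in the definition of $\tilde I$
is $s-o(K/d)$, so (iii) and \eqref{bk} give
$\tilde I(s)\ge b_k(s)-o_P(k)$ uniformly. Thus $\log L_k\le o_P(k)$ for
$\tilde X$. Proposition \ref{upgrade}, applied to the pair $k'<k$, completes
the proof of (a).

\smallskip

(b) The hypothesis implies that $\D_1(K)\to0$, and hence $\D_1(k)\to0$. So
for a $k$-frame $\theta$, the variable $\sqrt k\log(|X_\theta|/\sqrt k)$
converges in law to $N(0,\frac12)$. It is the sum of
$\sqrt k\log(|X|/\sqrt d)$ and an independent variable which is
asymptotically $N(0,\frac{1-\kappa}2)$. Dividing characteristic functions
shows that the former is asymptotically $N(0,\frac\kappa2)$. This is (i) for
$k$, and so (i) holds for $k'$. Theorem \ref{far} then gives (iii) for $k'$.

It remains to prove (ii). Let $r=1-\frac\delta2$. If $|\psi|\le1$, then
$y\mapsto\E\psi(\sqrt r\,y+\sqrt{1-r}\,Z_K)$ has Lipschitz constant at most
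$(1-r)^{-1/2}$. Hence $\D_0(K)\to0$ for the vector $X^{(r)}$. Since
$rk\ge k'$, condition (ii) for $X^{(r)}$ and $k$ implies (ii) for $X$ and
$k'$. We may therefore assume that $\D_0(K)\to0$ for $X$ itself, and prove
(ii) for $k$.

Let $E\subset E'$ be Haar-distributed subspaces of dimensions $k$ and $K$,
and now let
\[
Y=P_EX,\qquad V=Y/|Y|,\qquad A=|Y|-\sqrt k,\qquad
R=\sqrt\kappa\,(|X|-\sqrt d).
\]
By (i), $A$ and $R$ are tight. Write $\E^\gamma$ for expectation when $X$ is
standard Gaussian. The variable $|P_{E'}X-Y|^2$ is $|X|^2-|Y|^2$ times an
independent beta variable, so
\[
A':=\sqrt k\log\frac{|P_{E'}X-Y|^2}{K-k}
=\frac{2(R-\kappa A)}{1-\kappa}+N+o_P(1),
\]
where $N$ is independent of $(X,E)$ and has a possibly degenerate Gaussian
limit. The laws of $(V,A,A')$ under $\E$ and $\E^\gamma$ differ by $o(1)$ in
total variation. Dividing by the characteristic function of $N$, we get
\begin{equation}\label{deconv}
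\sup_{0\le\psi\le1}\big|(\E-\E^\gamma)[\psi(V)F(A,R)]\big|\to0
\end{equation}
for every $F$ of the form $e^{i(\lambda_1A+\lambda_2R)}$. By tightness and
trigonometric approximation, \eqref{deconv} holds for all bounded continuous
$F$.

Let $\xi=X^{(\kappa)}$, and put
\[
\tilde V=\xi/|\xi|,\qquad\tilde A=\langle X,\tilde V\rangle-\sqrt k,\qquad
\tilde C=|\xi|-\sqrt d.
\]
Given $X$, $\tilde C$ and $\tilde A=a$, the vector $\tilde V$ is uniform on
the set of unit vectors $v$ with $\inprod Xv=\sqrt k+a$. The same is true of
$V$, given $X$ and $A=a$. Moreover, the conditional laws of $A$ and of
$(\tilde A,\tilde C)$ given $X$ depend only on $R$, and not on $\mu$.

To find their limits, let $\sqrt k+x_1$ be the component of $\xi$ along $X$,
and let $\sqrt{d-k}+x_2$ be the length of its orthogonal component. Then
$x_1\sim N(R,1-\kappa)$, while $x_2$ is independent of $x_1$ and is
asymptotically $N(0,\frac{1-\kappa}2)$ in total variation. With $\alpha$ the
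angle between $X$ and $E$, as in Step 1 above,
\begin{gather*}
\tilde C=\sqrt\kappa\,x_1+\sqrt{1-\kappa}\,x_2+o(1),\qquad
\tilde A=R+x_1-\sqrt\kappa\,\tilde C+o(1),\\
A=R-\sqrt{1-\kappa}\,\sqrt d\,(\alpha-\alpha_0)+o(1),
\end{gather*}
where the errors are small in $C^1$ on bounded sets. So the two conditional
laws converge in total variation, locally uniformly in $R$, to nondegenerate
Gaussian laws with jointly continuous densities $p(a|R)$ and $q(a,c|R)$. It
follows that for continuous compactly supported $\chi$, uniformly in
measurable $\Psi:\R^d\to[0,1]$,
\[
\E\big[\Psi(\xi)\chi(\tilde A,R,\tilde C)\big]
=\int\E\Big[\Psi\big((\sqrt d+c)V\big)\chi(A,R,c)
\frac{q(A,c|R)}{p(A|R)}\Big]dc+o(1),
\]
and likewise for $\E^\gamma$. By \eqref{deconv} and dominated convergence,
the two right-hand sides differ by $o(1)$. Since $(\tilde A,R,\tilde C)$ is
tight, the factor $\chi$ can be removed. Under $\E^\gamma$ the vector $\xi$
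is standard Gaussian, so this proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{tensor}]
Let $h(q)=-q-\log(1-q)$, and let $P_\lambda$ be the law of
$\sqrt{\lambda m}\,U^{\otimes p}+Z$. We use two facts about this model, from
Jagannath, Lopatto and Miolane \cite{JLM} (see also \cite{LML}). First,
$P_\lambda$ and $\gamma_d$ merge in total variation if
$\lambda<\lambda_*:=\inf_{0<q<1}h(q)/q^p$. Second, for each $\lambda$, the
relative entropy of $P_\lambda$ with respect to $\gamma_d$ is
$\frac m2\sup_{0\le q<1}[\lambda q^p-h(q)]+o(m)$.

Condition (i) is clear. Since $\kappa\sqrt d\to0$, the first fact gives (ii)
when $c\alpha<\lambda_*$, and in particular when $\alpha<\alpha_*$. By
symmetry, for the vector $\sqrt d\,U^{\otimes p}$ the function $I_x(s)$
equals the mutual information at every point of the support. This is $sd/2$
minus the relative entropy above, with $\lambda=sd/m$. Lemma \ref{smooth}
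therefore gives a profile of $X$ which satisfies, for $t=sd=O(m)$,
\[
I(s)=\frac12\inf_{0\le q<1}\big[t(1-cq^p)+mh(q)\big]+o(m).
\]
For $k\le t=O(m)$ we have $b_k(s)=\frac k2\log\frac{et}k+o(m)$. For given
$q$ the best choice of $t$ is $k/(1-cq^p)$, so the maximum of $b_k-I$ over
this range is
\[
\frac m2\sup_{0\le q<1}\big[-\alpha\log(1-cq^p)-h(q)\big]+o(m).
\]
This is of order $m$ if $\alpha>\alpha_*$, and is $o(m)$ if
$\alpha<\alpha_*$. In the latter case, $I(s)=t/2+o(m)\ge b_k(s)-o(m)$ for
$t\le k$, while $I(s)\ge\frac d2\log(1+(1-c)s)\ge b_k(s)$ once $t/k$ exceeds
a large constant. So (iii) holds. Apply Theorem \ref{main}(a) with a
slightly larger value of $\alpha$ if $\alpha<\alpha_*$, and Theorem
\ref{far} with a small $\delta$ if $\alpha>\alpha_*$.
\end{proof}

\end{document}
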